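# Noncrossing partitions, trees, and the classification of free quantum groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify the categories of noncrossing partitions on an arbitrary colour set: they correspond bijectively to certain group actions on trees. For $N\ge 80$ we then remove the assumption that intertwiner spaces are spanned by partitions. We determine all compact quantum groups $S_N^+\subset G\subset U_N^+$, and show that those containing $H_N^+$ are automatically easy. In particular, $H_N^+$ is a maximal quantum subgroup of $O_N^+$.

## 1. Introduction

Let $\mathcal A$ be a set of colours with an involution $x\mapsto\bar x$. A category $\mathcal C$ of $\mathcal A$-coloured partitions defines a compact quantum group $G_N(\mathcal C)$. It is generated by unitary representations $u^x$ on $\mathbb C^N$ with $u^{\bar x}=\overline{u^x}$, whose intertwiners are spanned by the maps $T_p$, $p\in\mathcal C$ [BS, F1]. Quantum subgroups of $U_N^+$ of this form are called *easy*.

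There are two basic classification problems in the noncrossing setting.

**Problem 1: classify the categories of noncrossing partitions.** This was done for one colour by Banica–Speicher and Weber [BS, W], and for two mutually inverse colours by Tarrago–Weber [TW]. Freslon treated the block-stable categories [F1] and two self-inverse colours [F2]. He wrote in [F2] that a complete classification "seems out of reach for the moment".

**Problem 2: classify all quantum groups $S_N^+\subset G\subset U_N^+$.** Here intertwiners may be arbitrary linear combinations of noncrossing partitions. Gromada and Weber found non-easy examples, beginning with a computer search among generators on at most four points [GW1–3]. To my knowledge, no classification was known for any $N\ge5$, and $H_N^+\subset O_N^+$ was known to be maximal only among easy quantum groups. Maximality results without easiness are scarce. One is known for $O_N\subset O_N^*$ [BBCC], while those for $S_N\subset S_N^+$ require a bound on $N$, on the number of points, or on the number of terms [B2, M].

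We solve Problem 1 completely, and Problem 2 for $N\geq 80$.

### Trees

An **$\mathcal A$-tree** consists of:

- a group $\Pi$ with generators $(g_x)_{x\in\mathcal A}$ satisfying $g_{\bar x}=g_x^{-1}$;
- a bipartite graph $T$, possibly with parallel edges, whose vertices are white or black, each black vertex being *thick* or *thin*;
- a type-preserving action of $\Pi$ on $T$, a white vertex $o$, and edges $(\varepsilon_x)_{x\in\mathcal A}$ at $o$.

These are subject to three axioms.

- **(T1)** Every white vertex is a translate of $o$, and every edge is a translate of some $\varepsilon_x$.
- **(T2)** The edges $\varepsilon_x$ and $g_x\varepsilon_{\bar x}$, which may coincide, have the same black end. If this end is thin, it lies on no other edge.
- **(T3)** Identifying parallel edges at thin vertices turns $T$ into a tree.

For a word $w=x_1\cdots x_n$ put $g_w=g_{x_1}\cdots g_{x_n}$ and
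$$\varepsilon_i^-=g_{x_1\cdots x_{i-1}}\varepsilon_{x_i},\qquad \varepsilon_i^+=g_{x_1\cdots x_i}\varepsilon_{\bar x_i}.$$
The edges $\varepsilon_1^-,\varepsilon_1^+,\dots,\varepsilon_n^-,\varepsilon_n^+$ form the *walk of $w$*, from $o$ to $g_wo$. A noncrossing partition of $w$ is **compatible** if each block $i_1<\dots<i_k$ satisfies the following:

- if $k=1$, then $\varepsilon_{i_1}^-$ and $\varepsilon_{i_1}^+$ have the same white end;
- if $k\ge2$, then $\varepsilon^+_{i_l}=\varepsilon^-_{i_{l+1}}$ for all $l\in\mathbb Z/k$;
- if $k\ge3$, then the common black end of these edges is thick.

Let $\mathcal C_T(w)$ be the set of compatible partitions of $w$ if $g_w=1$, and the empty set otherwise.

**Theorem A.** *For every colour set $\mathcal A$, the map $T\mapsto\mathcal C_T$ is a bijection from isomorphism classes of $\mathcal A$-trees onto categories of noncrossing $\mathcal A$-coloured partitions.*

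For one colour, $T$ is a single edge (with $\Pi=1$ or $\mathbb Z_2$), a path with two edges, or a double edge. The first three may be thick or thin, and the last is thin. These are the seven categories of [BS, W].

For two self-inverse colours, let $S_3$ act on a star with white centre, thick leaves and edges $1,2,3$. Take $g_x=(23)$, $\varepsilon_x=1$, $g_y=(13)$, $\varepsilon_y=2$. The category has blocks of size three and two-coloured blocks, but does not contain the one-block partition of $xyyx$. It appears to be missing from [F2, §7.2].

### Beyond easiness

**Theorem B.** *Let $N\ge80$. Let $G$ be a compact quantum group generated by unitary representations $(u^x)_{x\in\mathcal A}$ on $\mathbb C^N$ with $u^{\bar x}=\overline{u^x}$. Suppose that $H_N^+\subset G$, with each $u^x$ restricting to the fundamental representation. Then $G=G_N(\mathcal C)$ for a category $\mathcal C$ of noncrossing partitions. In particular, every $H_N^+\subset G\subset U_N^+$ is easy.*

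Put $f=N^{-1/2}\sum e_i$ and $V_N=f^\perp\subset\mathbb C^N$, and let $P$ be the projection onto $V_N$. The unitaries
$$D_\omega=\omega ff^*+P,\qquad|\omega|=1,$$
commute with $S_N^+$. We identify $V_{N+1}$ with $\mathbb C^N$ by a fixed real $S_N^+$-equivariant unitary.

For groups $\Lambda\subset\Gamma$, define $S_M^+(\Gamma,\Lambda)$ by imposing on $\mathbb C\Gamma*\mathcal O(S_M^+)$ that $\Lambda$ commutes with $\mathcal O(S_M^+)$. Let $v$ be its representation on $V_M$ coming from $S_M^+$.

**Theorem C.** *Let $N\ge80$. Up to conjugation by some $D_\omega$, the quantum groups $S_N^+\subset G\subset U_N^+$, with fundamental representation $u$, are exactly the following.*

1. *The easy quantum groups of noncrossing categories, listed in [TW].*
2. *$S_{N+1}^+(\Gamma,\Lambda)$ with $\Gamma=\langle s\rangle$ cyclic, $\Lambda$ any subgroup, and $u=vs$.*
3. *$S_N^+(\Gamma,\Lambda)$ with $\Gamma=\langle s,t\rangle$ any two-generated group, $\Lambda$ any subgroup, and $u=t\oplus vs$ on $\mathbb Cf\oplus V_N$.*
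4. *$G_{N-1}(\mathcal C)$ with $u=t\oplus u^x$ on $\mathbb Cf\oplus V_N$. Here $\mathcal C$ is a category of noncrossing pairings on four colours $x,\bar x,y,\bar y$ containing $bb^*$, where $b$ is the pair coloured $y\bar x$, and $t$ is the one-dimensional representation spanned by $T_b$.*

The categories in (4) are classified by Theorem A.

**Corollary D.** *Let $N\ge80$. Up to conjugation by $D_{-1}$, the quantum groups $S_N^+\subset G\subset O_N^+$ acting irreducibly on $\mathbb C^N$ are $O_N^+$, $H_N^+$, $S_{N+1}^+$ and $S_{N+1}^+\times\mathbb Z_2$. Both $H_N^+$ and $S_{N+1}^+\times\mathbb Z_2$ are maximal in $O_N^+$.*

The range $5\le N<80$ is left open.

The proof of Theorem A is in the spirit of Stallings folding [St]. The difficulty in Theorems B and C is to exclude exotic relations of arbitrarily high degree. We first analyse products of two small representations, in the spirit of [BJ]. We then transport a hypothetical new relation to $SO_q(3)$ by monoidal equivalence, a technique going back to [BDV]. There it must be annihilated by the raising operator, and we show that one term of this equation outweighs all the others.

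## 2. Proof of Theorem A

We usually write partitions on one (lower) line. A category is then a family of sets $\mathcal C(w)$ containing the empty partition and the pairs coloured $x\bar x$. It is stable under concatenation $\otimes$, rotation, reflection $p\mapsto\bar p$, and contraction of adjacent points coloured $x\bar x$. Composition and adjoints refer to two-line rotations.

**Lemma 2.1.** *In an $\mathcal A$-tree, a word $w$ has a compatible partition if and only if $g_wo=o$.*

*Proof.* Each outer block of a compatible partition starts and ends at the same white vertex, so the condition is necessary.

For the converse, use induction on $n=|w|$. The case $n\le1$ is clear. If the walk returns to $o$ before its end, split $w$ there. Otherwise the first and last points pass through the same black vertex $\beta$, by (T3). This vertex has two distinct white neighbours, hence no parallel edges.

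Put all points passing through $\beta$ in one block. Between successive passages the walk leaves and returns by the same edge, so induction applies to the intervening words. If $\beta$ is thin, each passage uses both of its edges. The second passage then returns to $o$, so the block is a pair. ∎

**Step 1: $\mathcal C_T$ is a category.** Only contraction needs comment. If $x_{i+1}=\bar x_i$, then $\varepsilon_i^\pm=\varepsilon_{i+1}^\mp$, and deleting these two points does not change the other edges.

At a thick vertex the cyclic equalities also hold for singletons, by (T3). The identities $\varepsilon_i^\pm=\varepsilon_{i+1}^\mp$ splice the cyclic equalities into those of the contracted block.

At a thin vertex, two pairs merge into a compatible pair in the same way. A pair and a singleton merge into a singleton, which is compatible because that vertex has only one white neighbour. In the remaining cases the blocks disappear.

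**Step 2: the graph of a category.** Let $\mathcal C$ be a noncrossing category. The words with $\mathcal C(w)\neq\emptyset$ are stable under products, reflection, rotation, and insertion or deletion of $x\bar x$. Hence there is a quotient $\Pi$ of $\langle g_x\mid g_xg_{\bar x}=1\rangle$ in which
$$g_w=1\iff\mathcal C(w)\ne\emptyset .$$

Call a one-line partition $b$ *admissible* if $bb^*\in\mathcal C$, or equivalently $b\otimes\bar b\in\mathcal C$. A union of blocks of $p\in\mathcal C$ that forms an interval is admissible: rotate it to be the lower row and take $pp^*$, as in [F2]. We have the following replacement rule.

**(R)** *If $b$ is admissible on $w$ and $g_{w'}=g_w$, then $w'$ has an admissible partition. Any such partition $b'$ can replace an interval $b$ in any member of $\mathcal C$.*

Indeed, choose $r\in\mathcal C$ from $w$ to $w'$. Then $rb$ is admissible, and $b'b^*=(b'b'^*)r(bb^*)\in\mathcal C$.

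Let $\Gamma\subset\Pi$ be the subgroup of those $g_w$ for which $w$ has an admissible partition. The white vertices are $\Pi/\Gamma$, with $o=\Gamma$.

On $\Pi\times\mathcal A$, write $(g,x)\sim(h,y)$ if there is $p\in\mathcal C(\bar xwyw')$ with $g_w=g^{-1}h$ in which the displayed points $\bar x,y$ are consecutive points of a block. Pairs give reflexivity, reflection gives symmetry, and contracting $y$ with $\bar y$ gives transitivity. The classes $[g,x]$ are the edges, and $\varepsilon_x=[1,x]$. The white end $g\Gamma$ of $[g,x]$ is well defined, since $p$ induces an admissible partition on $w$.

The black vertices are the classes of edges for the equivalence relation generated by $[g,x]\approx[gg_x,\bar x]$.

Call a colour $x$ thick if the one-block partition of $x\bar xx\bar x$ is in $\mathcal C$. A point of thick colour can be tripled into $x\bar xx$ within its block.

Conversely, the colour of any point in a block of size at least three is thick. To see this, rotate $p$ so that its lower row runs from that point to the next point of its block. The four corners of $r=pp^*$ then form a block. Rotate $r$ so that its two left corners form the lower row, and take $rr^*$.

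Thus colours sharing a block are all thick or all thin, and black vertices inherit a type. If $x$ is thin, the block witnessing $(g,x)\sim(h,y)$ is a pair. Reading this pair from its other side gives $(hg_y,\bar y)\sim(gg_x,\bar x)$. So $[g,x]\mapsto[gg_x,\bar x]$ is a well-defined involution on thin edges.

We have now obtained (T1) and (T2), and $\mathcal C\subset\mathcal C_T$ by construction.

**Step 3: (T3) holds.** Let $T'$ be obtained by identifying parallel edges at thin vertices. It is connected, because the $g_x$ generate $\Pi$.

The two edges of an admissible singleton coincide in $T'$. This is clear for a thin colour. For a thick colour $x$, use the singleton to detach the second point of the block $\bar xx\bar xx$. This gives $(g,x)\sim(gg_x,\bar x)$.

If $g_w\in\Gamma$, an admissible partition of $w$ therefore matches the steps of the walk of $w$ without crossings, and matched steps traverse the same edge of $T'$ in opposite directions. So this walk is null-homotopic.

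Fix a lift of $o$ to the universal cover of $T'$, and lift $g_wo$ to the end of the lifted walk of $w$. This is independent of $w$: if $g_wo=g_{w'}o$, apply the preceding paragraph to $\bar ww'$ and translate by $g_w$. Lift each edge at the lift of its white end. Comparing $w$ and $wx$ shows that the lifts of $[g_w,x]$ and $[g_{wx},\bar x]$ have the same black end. The universal cover thus has a section, so $T'$ is a tree.

**Step 4: $\mathcal C_T\subset\mathcal C$.** By (R), applied to the empty partition, it suffices to show that every compatible partition $b$ of a word $w$ is admissible. We use induction on $|w|$. As in Lemma 2.1, $g_w\in\Gamma$, so $w$ has some admissible partition $c$. This settles the case of a singleton, and concatenations follow by induction.

Otherwise $b$ has one outer block, with colours $y_1,\dots,y_k$, $k\ge2$, and partitions $b_1,\dots,b_{k-1}$ between its points. These are admissible by induction. By the definition of $\sim$ and (R), some $p_l\in\mathcal C$ contains the interval $y_l\,b_l\,y_{l+1}$ with its ends joined.

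In the thin case $k=2$, and $b$ is a union of blocks of $p_1$ forming an interval. So it is admissible.

In the thick case, triple the point $y_{l+1}$ so that its block extends beyond the interval, and rotate the interval to be the lower row. Then $r_l=p_lp_l^*$ has its four corners joined and a copy of $b_l$ on each row. Compose all the $r_l$, padded with identities, to get $r\in\mathcal C$ from $w$ to $w$. Then $b=rc$ is admissible.

**Step 5: uniqueness.** Apply Step 2 to $\mathcal C_T$ for a given $\mathcal A$-tree. By Lemma 2.1 we recover $\Pi$. Admissible now means compatible, so $\Gamma$ is the stabiliser of $o$.

Clearly $(g,x)\sim(h,y)$ implies $g\varepsilon_x=h\varepsilon_y$. Conversely, suppose these edges are equal. Choose $w$ with $g_w=g^{-1}h$, and a compatible partition $b$ of $w$. On the word $\bar xwy\,\bar y\bar wx$ place $b$ and $\bar b$. Join the other four points in one block in the thick case, and in the pairs $\bar xy$, $\bar yx$ in the thin case. The result lies in $\mathcal C_T$, so we recover the edges.

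Thin vertices are recovered by (T2). Given two edges at a thick vertex, (T1) provides a translated walk that first enters the vertex by one and finally leaves by the other. Between successive passages it leaves and returns by the same edge, so the two edges are $\approx$-equivalent. Finally, the block $x\bar xx\bar x$ detects thickness. ∎

## 3. Products of two small representations

From now on $N\ge80$, and $G$ is a compact quantum group of Kac type containing $S_N^+$. Representations are unitary and finite-dimensional. We write tensor products by juxtaposition, and $\operatorname{Inv}$ for $G$-invariant vectors. We use three known facts.

- **(F1)** The intertwiners of $S_N^+$ are spanned by noncrossing partitions. Its irreducibles $v_0=1,\ v_1=V_N,\ v_2,\dots$ have the fusion rules of $SO(3)$, and $\dim v_2=N^2-3N+1$ [B1, BS].
- **(F2)** If $q+q^{-1}=\sqrt N$ with $0<q<1$, then $\operatorname{Rep}S_N^+$ is unitarily monoidally equivalent to the category of integer-spin representations of $U_q(\mathfrak{su}_2)$ [DV, So].
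- **(F3)** $H_N^+$ has no nontrivial one-dimensional representation. Its fundamental representation $u$ is irreducible, and $u\bar u=M_N(\mathbb C)$ has three irreducible summands: the scalar, traceless diagonal and off-diagonal matrices [BV].

Since $G$ is of Kac type, invariant tensors are stable under cyclic rotation, and ordinary left and right partial traces preserve intertwiners. In particular, the reduced density matrix $\rho_I$ of a unit invariant tensor on an interval $I$ of legs is an intertwiner. If it is supported on an irreducible subrepresentation, it is the projection onto it divided by its dimension.

A **character** is a one-dimensional representation. A **letter** is an irreducible representation of $G$ whose restriction to $S_N^+$ is $v_1$ or $v_0\oplus v_1$. We realise letters on $V_N$ or $\mathbb C^N$, with the standard action of $S_N^+$. Tensoring with a character does not change invariant subspaces.

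For letters $x,y$, the product $xy$ contains $v_2$ exactly once. Let $[xy]$ be the unique irreducible $G$-summand containing it. Define $\lambda(x)$ by
$$x\bar x=1\oplus\lambda(x)\oplus[x\bar x].$$

**Lemma 3.1.** *For a letter $x$, the representation $\lambda(x)$ is zero or a letter. After conjugating by some $D_\omega$ if $\dim x=N$, one of the following holds.*

- *Type O: $\lambda(x)=0$.*
- *Type H: $\dim x=N$, and $\lambda(x)$ is the space of traceless diagonal matrices.*
- *Type S: $x$ acts on $V_M$ with $M\in\{N,N+1\}$, and $\lambda(x)$ is the $S_M^+$-invariant copy of $V_M$ in $V_M\otimes V_M$.*

*For $N$-dimensional letters of types H and S, $\omega$ is unique. In type S we have $x=As$, where $s$ is a character, $A\cong\lambda(x)$, and $1\oplus A$ is a magic unitary on $\mathbb C^M$.*

We call a letter in one of these forms *normalised*.

*Proof.* If $\dim x=N-1$, then $x$ has type O or S by (F1). Let $\dim x=N$, so that $x\bar x=M_N(\mathbb C)$. Its $v_1$-isotypic part is $V_N\otimes\mathbb C^3$, through the three orthogonal isometries
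$$a\mapsto af^*,\qquad a\mapsto fa^T,\qquad a\mapsto(1-2/N)^{-1/2}P\operatorname{diag}(a)P.$$
The traceless $S_N^+$-invariant matrices form a line, whose unit vectors $z$ satisfy $\|zf\|^2=\|z^*f\|^2=(N-1)/N$.

A subrepresentation $Y\subset\lambda(x)$ consists of $\epsilon\in\{0,1\}$ copies of this line and a space $V_N\otimes Q\mathbb C^3$, where $Q$ is a projection of some rank $b$. Both partial traces of the projection onto $Y$ are scalar. So an orthonormal basis $(y_k)$ of $Y$ satisfies
$$\sum\|y_kf\|^2=\sum\|y_k^*f\|^2=\dim Y/N,$$
which gives
$$Q_{11}=Q_{22}=\frac bN-\epsilon\,\frac{N-2}{N(N-1)} .$$
Thus $b=0$ forces $\epsilon=0$, and $b=\operatorname{Tr}Q\le1+2b/N$ forces $b\le1$. Hence $\lambda(x)$ is zero or a letter.

Suppose $\lambda(x)\ne0$. The range of $Q$ is spanned by a unit vector $(\alpha,\beta,\gamma)$ with $\gamma>0$, and $|\alpha|=|\beta|\neq0$ depends only on $\epsilon$. Since $\lambda(x)$ is stable under matrix adjoints, $\beta=\bar\alpha$. Conjugation by $D_\omega$ multiplies $\alpha$ by $\bar\omega$. So for each $\epsilon$, the $D_\omega$ act simply transitively on the possible subspaces. The quantum groups $H_N^+$ and $S_{N+1}^+$ realise $\epsilon=0$ and $\epsilon=1$. This proves the trichotomy and the uniqueness of $\omega$.

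In type S, identify real multilinear forms on $V_M$ with tensors, and put
$$(a,b)=\sum a_ib_i,\qquad \tau(a,b,c)=\sum a_ib_ic_i.$$
Transport $\lambda(x)$ along $\tau$ to a representation $A$ on $V_M$, so that $\tau\in\operatorname{Inv}(x\bar x\bar A)$. As $\tau$ is real and symmetric, $\bar A=A$.

Contracting three copies of $\tau$ in a triangle along their $x$-legs gives $(1-3/M)\tau\in\operatorname{Inv}(AAA)$. Hence the blocks of sizes one, two and three are invariant for $1\oplus A$, which is therefore magic.

The two planar contractions of two copies of $\tau$ give the following elements of $\operatorname{Inv}(AAx\bar x)$:
$$\sum a_ib_ic_id_i-\tfrac1M(a,b)(c,d),\qquad \sum a_ib_ic_id_i-\tfrac1M(b,c)(a,d).$$
Since $(a,b)(c,d)$ is invariant, so is $(b,c)(a,d)$. After rotation, this says that the pairing vector spans a character $s\subset Ax$. Thus $\sum_kA_{ik}x_{jk}=\delta_{ij}s$, that is, $x=As$. ∎

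The conjugate of a normalised letter is normalised and has the same type. In type S this follows from $\bar x=s^{-1}A$. In type H it follows by rotating $\sum e_i^{\otimes4}$, the projection onto the diagonal. Type O follows by elimination.

**Lemma 3.2.** *Let $a,b,c,d$ be letters and $0\ne\xi\in\operatorname{Inv}([ab]cd)$. There is a character $s\subset bc$ such that $\xi$ has a nonzero component in $asd$.*

*Proof.* Take $\|\xi\|=1$. Let $\eta\in V_N^{\otimes4}$ be the unit vector pairing legs $2,3$ and legs $1,4$. The $S_N^+$-invariant vectors of $v_2\otimes cd$ form a line. The projections of $\xi$ and $\eta$ onto it have squared norms
$$\frac{\dim v_2}{\dim[ab]}\qquad\text{and}\qquad\frac{\dim v_2}{(N-1)^2}.$$
Both are at least $1-3/N$, so $|\langle\xi,\eta\rangle|\ge1-6/N$. The reduced density matrix of $\xi$ on $bc$ therefore has an eigenvalue at least $(1-6/N)^2>1/2$. Since its trace is one, the eigenspace is a line. This line is the required character. ∎

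**Lemma 3.3.** *For letters $x,y$ we have $xy=[xy]\oplus z\oplus s$, where $z$ is zero or a letter and $s$ is zero or a character. Moreover:*

- *$z\neq0$ if and only if $\lambda(\bar x)\cong\lambda(y)\ne0$;*
- *if $s\ne0$, then $y\cong\bar xs$ and $\lambda(\bar x)\cong\lambda(y)$.*

*Proof.* If $xy$ contains a character $s$, Frobenius reciprocity gives $y\cong\bar xs$. Then $xy\cong x\bar xs$ and $y\bar y\cong\bar xx$, and Lemma 3.1 gives everything.

Otherwise $[\bar xx]\not\cong[y\bar y]$, by Lemma 3.2 applied to $\bar x,x,y,\bar y$. So the space $\operatorname{End}(xy)\cong\operatorname{Hom}(\bar xx,y\bar y)$ has dimension two if $\lambda(\bar x)\cong\lambda(y)\neq0$, and one otherwise. In the first case $xy=[xy]\oplus z$ with $z$ irreducible, and we must show that $z$ is a letter. Normalise $x$ and $y$.

If $y=At$ has type S, then $A\subset\bar xx$. So $x\subset xA$, and $z\cong xt$. The case where $x$ has type S is symmetric.

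If both have type H, the isomorphism between the traceless diagonals is scalar, by Schur's lemma for $S_N^+$. So the projection onto the diagonal intertwines $\bar xx$ with $y\bar y$. By rotation, $\operatorname{span}(e_i\otimes e_i)\subset xy$ is invariant. It must be $z$. ∎

**Lemma 3.4.** *Let $t,x,y$ be letters, with $xy=[xy]\oplus z\oplus s$ and $z\ne0$. The projection $txy\to tz$ maps*
$$W=[tx]y\ \cap\ t([xy]\oplus z)$$
*into $[tz]$. The mirror statement also holds.*

*Proof.* $W$ contains no character, because $[tx]$ is irreducible and larger than $y$. A letter $c\subset W$ would give a nonzero vector of $\operatorname{Inv}([tx]y\bar c)$ contradicting Lemma 3.2. By Lemma 3.3, $W$ therefore has no nonzero map to $tz\ominus[tz]$. Conjugation gives the mirror statement. ∎

For a word $w=x_1\cdots x_n$ of letters, define
$$[w]=\bigcap_{i=1}^{n-1}x_1\cdots x_{i-1}[x_ix_{i+1}]x_{i+2}\cdots x_n ,$$
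with $[x]=x$ and $[\emptyset]=1$. Put $d_r=\dim[x_1\cdots x_r]$. The space $[x_1\cdots x_r]$ is the kernel of the projection
$$[x_1\cdots x_{r-1}]x_r\to[x_1\cdots x_{r-2}](z\oplus s),$$
where $z\oplus s\subset x_{r-1}x_r$ is given by Lemma 3.3. This yields the Golod–Shafarevich-type inequality $d_r\ge(N-1)d_{r-1}-(N+1)d_{r-2}$. Induction gives $d_r\ge(N-3)d_{r-1}$, so
$$\dim[w]\ge(N-3)^{|w|}.\tag{1}$$

## 4. There are no long relations

**Proposition 4.1.** *Let $k\ge2$, and suppose that $[w]$ is irreducible whenever $|w|\le k$. Then $\operatorname{Inv}[w]=0$ whenever $1\le|w|\le2k+2$.*

*Proof.* The case $|w|=1$ is clear. Suppose that $\xi\in\operatorname{Inv}[x_1\cdots x_n]$ is a unit vector, with $2\le n\le2k+2$.

**Transport.** Let $\Phi$ be restriction to $S_N^+$ followed by the equivalence (F2). We suppress its unitary tensor structure. Each $\Phi(x_j)$ is the spin-one representation, possibly plus a trivial one, so it has dimension at most four.

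We use elements $L,E\in U_q(\mathfrak{su}_2)$ with
$$\Delta L=L\otimes L,\qquad\Delta E=E\otimes1+L\otimes E .$$
On the trivial representation $L=1$ and $E=0$. After scaling $E$, the spin-one representation has an orthonormal basis $|{-1}\rangle,|0\rangle,|1\rangle$ in which
$$L|m\rangle=q^{2m}|m\rangle,\qquad E=q^{-1}|0\rangle\langle-1|+|1\rangle\langle0| .$$
Put $B=|1\rangle\langle0|$, extended by zero on the trivial summand. On each $\Phi(x_j)$,
$$\|B\|=\|qE\|=\|EL^{-1}\|=1,\qquad L^{1/2}BL^{-1/2}=qB,\qquad L^{1/2}EL^{-1/2}=qE.\tag2$$
Subscripts on $L,E,B$ indicate legs. For $0\le b\le n$ set
$$\hat\xi=\Phi(\xi),\qquad K_b=L_1\cdots L_b,\qquad \xi_b=K_b\hat\xi.$$
Invariance of $\hat\xi$ gives $K_n\hat\xi=\hat\xi$ and
$$\sum_{j=1}^nE_j\xi_{j-1}=0.\tag3$$

The pairing vector of $V_N\otimes V_N$ has squared norm $N-1=q^{-2}+1+q^2$. Up to a phase, its image under $\Phi$ is therefore
$$q^{-1}|1,-1\rangle-|0,0\rangle+q|{-1},1\rangle .$$
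So $\Phi$ turns left partial traces into $\operatorname{Tr}(L\,\cdot)$ and right partial traces into $\operatorname{Tr}(L^{-1}\cdot)$. For $I=\{b+1,\dots,c\}$ and an operator $Y$ on these legs, this means
$$\operatorname{Tr}(\Phi(\rho_I)Y)=\langle\hat\xi,K_bY(L_{c+1}\cdots L_n)^{-1}\hat\xi\rangle=\langle\xi_b,YL_I\xi_b\rangle,$$
where $L_I=\prod_{j\in I}L_j$. As $L_I$ commutes with $\Phi(\rho_I)$, every operator $X$ on these legs satisfies
$$\langle\xi_b,X\xi_b\rangle=\operatorname{Tr}\big(\Phi(\rho_I)L_I^{-1}X\big).\tag4$$

If $|I|\le k$, the hypothesis shows that $\rho_I$ is the projection onto $[x_{b+1}\cdots x_c]$ divided by its dimension. Taking $X=L_I$ and using (1),
$$\langle\xi_b,\xi_c\rangle=\operatorname{Tr}\Phi(\rho_I)\le\theta^{\,c-b},\qquad\theta=\frac4{N-3}.\tag5$$

Now put $a=\lfloor n/2\rfloor$ and $c_j=\langle B_{a+1}\xi_a,E_j\xi_{j-1}\rangle$. By (3), $\sum c_j=0$. We show that $c_{a+1}$ is too large for this.

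**The main term.** By (4),
$$c_{a+1}=\frac{\operatorname{Tr}(L^{-1}B^*E)}{\dim x_{a+1}}=\frac1{\dim x_{a+1}}\ge\frac1N .$$

**The term $j=a$.** Since $\xi_a=L_a\xi_{a-1}$ and $L^{-1}B^*=B^*$, formula (4) gives
$$c_a=\operatorname{Tr}\big(\Phi(\rho_{\{a,a+1\}})(E\otimes B^*)\big).$$
The trace norm of $E\otimes B^*$ is $1+q^{-1}\le1+\sqrt N$. By (1),
$$|c_a|\le\frac{1+\sqrt N}{(N-3)^2}.$$

**The other terms.** Put $\zeta_b=(K_aK_b)^{1/2}\hat\xi$ and $R_b=(K_bK_a^{-1})^{1/2}$. Then
$$\xi_a=R_b^{-1}\zeta_b,\qquad \xi_b=R_b\zeta_b,\qquad \|\zeta_b\|^2=\langle\xi_a,\xi_b\rangle.$$
For any operator $X$,
$$\langle B_{a+1}\xi_a,X\xi_b\rangle=\langle R_bB_{a+1}R_b^{-1}\zeta_b,\;R_b^{-1}XR_b\zeta_b\rangle .$$
Let $j\notin\{a,a+1\}$. Apply this identity with $(b,X)=(j-1,E_j)$ and with $(b,X)=(j,E_jL_j^{-1})$. By (2), whether $j<a$ or $j>a+1$, we get
$$c_j=\langle B_{a+1}\zeta_{j-1},\,qE_j\zeta_{j-1}\rangle=\langle B_{a+1}\zeta_j,\,E_jL_j^{-1}\zeta_j\rangle .$$
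Hence
$$|c_j|\le\min\big(\langle\xi_a,\xi_{j-1}\rangle,\langle\xi_a,\xi_j\rangle\big).$$
Write $j=a+r$ or $j=a+1-r$, with $2\le r\le k+1$. The distances from $a$ to $j-1$ and $j$ are $r-1$ and $r$, in some order. So (5) gives $|c_j|\le\theta^{\min(r,k)}$. These terms contribute at most
$$2(\theta^2+\dots+\theta^k+\theta^k)\le4\theta^2=\frac{64}{(N-3)^2}.$$

Altogether,
$$1\le\frac{N(65+\sqrt N)}{(N-3)^2}.$$
The right side decreases with $N$. At $N=80$ it is less than $80\cdot74/77^2=5920/5929$. This is a contradiction. ∎

**Theorem 4.2.** *For every nonempty word $w$ of letters, $[w]$ is irreducible and nontrivial.*

*Proof.* By (1), only irreducibility is in question. It holds for $|w|\le2$ by definition. Assume it for lengths at most $k$, where $k\geq2$, and let $w=ax$ with $|a|=k$. Decompose the middle of $[ax][\bar x\bar a]$ according to $x\bar x=1\oplus\lambda(x)\oplus[x\bar x]$. The first summand gives a map
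$$\operatorname{End}[w]\cong\operatorname{Inv}([ax][\bar x\bar a])\longrightarrow\operatorname{Inv}([a][\bar a])=\mathbb C .$$
Let $\xi$ be in its kernel. If $\lambda(x)\neq0$, Lemma 3.4 and its mirror image show that the $\lambda(x)$-component of $\xi$ lies in $[a\,\lambda(x)\,\bar a]$. This word has length $2k+1$, so that component vanishes by Proposition 4.1. Thus $\xi\in[ax\bar x\bar a]$, and $\xi=0$ by the same proposition. Hence $\operatorname{End}[w]=\mathbb C$. ∎

**Corollary 4.3.** *Let $G\subset G'$, and let $\mathcal S$ be a set of representations of $G'$ whose coefficients generate the algebra $\mathcal O(G')$. Suppose that:*

- *(a) each member of $\mathcal S$ restricts to a letter or character of $G$, and restricts to the trivial character only if it is trivial;*
- *(b) for $x,y\in\mathcal S$, every letter or character of $G$ contained in $xy$ is $G'$-invariant and $G'$-isomorphic to a member of $\mathcal S$.*

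*Then $G=G'$.*

*Proof.* We show by induction on $n$ that the $G$-invariant vectors of $x_1\cdots x_n$, with $x_i\in\mathcal S$, are $G'$-invariant. For $n=1$ this is (a). If a factor is a character, (b) absorbs it into a neighbour.

Otherwise $[x_1\cdots x_n]$ has no invariant vector, by Theorem 4.2. Its orthogonal complement is the sum of the spaces
$$x_1\cdots x_{i-1}\big(x_ix_{i+1}\ominus[x_ix_{i+1}]\big)x_{i+2}\cdots x_n.$$
By Lemma 3.3 and (b), these are sums of shorter products of members of $\mathcal S$. Taking invariants commutes with sums of subrepresentations, so the induction closes.

Thus the Haar state of $G'$ factors through $\mathcal O(G)$. It is faithful on $\mathcal O(G')$, so $G=G'$. ∎

## 5. Automatic easiness

Let $G$ be generated by representations $u^x$ on $\mathbb C^N$, with $u^{\bar x}=\overline{u^x}$, each restricting to the fundamental representation of $S_N^+$. Let $\mathcal C$ be the category of noncrossing partitions $p$ for which $T_p$ is a $G$-intertwiner. Put $G'=G_N(\mathcal C)\supset G$.

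Call a $G$-subrepresentation of a tensor product of the $u^x$ **basic** if it is the range of $T_r$, where $r$ is noncrossing and has either no upper point, or one upper point that is not a singleton. A multiple of $T_r$ identifies it isometrically with $\mathbb C$ or $\mathbb C^N$. Its projection is a multiple of $T_{rr^*}$, so it is $G'$-invariant. Composing partitions also gives:

**($*$)** *A $G$-intertwiner between products of basic representations that is given by a single noncrossing partition is a $G'$-intertwiner.*

In particular, a basic character trivial on $G$ is trivial on $G'$.

Call a representation $X$ on $\mathbb C^N$ **thick** if the diagonal matrices in $X\bar X$ form an invariant subspace. Equivalently, $\sum e_i^{\otimes4}\in\operatorname{Inv}(X\bar XX\bar X)$. By rotation, $\bar X$ is then thick too.

The following proposition contains Theorem B.

**Proposition 5.1.** *We have $G=G'$ in each of the following cases:*

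- *(i) $H_N^+\subset G$ as in Theorem B;*
- *(ii) all $u^x$ are thick.*

*Proof.* Call an $N$-dimensional basic representation *good* if it is thick or if, in case (i), it restricts to the fundamental representation of $H_N^+$. The $u^x$ are good. By (F3), tensoring with basic characters preserves goodness.

A good representation $X$ contains exactly one letter $x$. If $x\ne X$, then $X$ is thick, $\mathbb Cf$ is a basic character, and $X=\mathbb Cf\oplus x$ is also a decomposition for $G'$.

Moreover, $\lambda(x)\ne0$ if and only if $X$ is thick. Indeed, if $X$ is thick, compression identifies the traceless diagonal of $X\bar X$ with $\lambda(x)$. If $X$ is not thick, then $x=X$, and (F3) forces $\lambda(x)=0$. The same statements apply to $\bar x\subset\bar X$.

Let $\mathcal S$ consist of the basic characters and the letters of good representations. Condition (a) of Corollary 4.3 holds by ($*$). For (b), it suffices to consider letters $x\subset X$ and $y\subset Y$ with $X,Y$ good.

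*Suppose $xy$ contains a letter.* Then $\lambda(\bar x)\cong\lambda(y)\neq0$, so $X$ and $Y$ are thick. As in Lemma 3.3, Schur's lemma and rotation show that
$$Z=\operatorname{span}(e_i\otimes e_i)\subset XY$$
is $G$-invariant. It is therefore basic. It is also thick, since the diagonal of $Z\bar Z$ is
$$Z\bar Z\ \cap\ X\otimes\operatorname{diag}(Y\bar Y)\otimes\bar X .$$
The compression $XY\to xy$ is a $G'$-intertwiner. The image of $Z$ is thus a $G'$-subrepresentation isomorphic to a sum of members of $\mathcal S$. It contains a copy of $v_1$, hence the unique letter of $xy$. If $x\ne X$ and $y\ne Y$, it is all of $v_0\oplus v_1\subset V_N\otimes V_N$, so it also accounts for any character in $xy$.

*Suppose $xy$ contains a character $s$.* Then $y\cong\bar xs$. If $\dim x=N-1$, then $X$ is thick and the previous case applies. So assume $x=X$ and $y=Y$. A vector spanning $s$ is $S_N^+$-invariant and has scalar reduced density matrices. It is therefore proportional to $\sum e_i\otimes D_\omega e_i$, and $D_\omega$ is an isomorphism $\bar Xs\to Y$.

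Since $\lambda(\bar x)\cong\lambda(y)$, either both of $X,Y$ are thick or neither is. If both are, $\omega=1$ by the uniqueness in Lemma 3.1. If neither is, $\omega=1$ by (F3). In both cases $s$ is basic.

Corollary 4.3 now applies. ∎

## 6. Proofs of Theorem C and Corollary D

### The listed quantum groups occur

Family (1) is clear. In families (2) and (3), $u$ generates because $v\subset(vs)\overline{(vs)}$ and $s\subset v(vs)$. Sending $\Gamma$ to $1$ exhibits $S_N^+$ as a subgroup.

In family (4), $u^y=tu^x$, so $u$ generates. Forgetting colours gives the subgroup $O_{N-1}^+$, acting trivially on $f$, and this contains $S_N^+$.

### The list is complete

Let $S_N^+\subset G\subset U_N^+$. By (F1), either $u$ is a letter $x$, or $u=t\oplus x$ with $t$ a character and $x$ a letter on $V_N$. Normalise $x$.

**Type H.** Here $u=x$ is thick, so $G$ is easy by Proposition 5.1.

**Type S.** Write $x=As$ on $V_M$. Let $\Gamma$ be the group of characters generated by $s$, and by $t$ if it is present. Put
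$$\Lambda=\{g\in\Gamma: gAg^{-1}\cong A\}.$$
For $g\in\Lambda$ the isomorphism is scalar. This follows from Schur's lemma if $M=N$. If $M=N+1$, it follows from the uniqueness in Lemma 3.1, since both letters are normalised. So $\Lambda$ commutes with the coefficients of $A$, and $v\mapsto A$ gives an inclusion $G\subset G'=S_M^+(\Gamma,\Lambda)$.

Take $\mathcal S=\Gamma\cup\Gamma v\Gamma$. Condition (a) of Corollary 4.3 is clear. For (b) it suffices to consider $v\otimes gv$ with $g\in\Gamma$.

- If $g\notin\Lambda$, then $\lambda(\bar A)\cong A$ and $\lambda(gA)\cong gAg^{-1}$ are not isomorphic. By Lemma 3.3, the product contains no letter or character of $G$.
- If $g\in\Lambda$, then $vgv=vvg$ already contains $g$ and $vg$ for $G'$. By Lemma 3.3 there are no others.

Thus $G=G'$, which is in family (2) or (3).

**Type O, with $u=x$.** If $uu$ contains no character, apply Corollary 4.3 with $G'=U_N^+$ and $\mathcal S=\{1,u,\bar u\}$. By Lemma 3.3 this gives $G=U_N^+$.

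Otherwise $uu$ contains a character $s$, spanned by some $\sum e_i\otimes D_\omega e_i$. Since
$$(D_\mu\otimes D_\mu)\sum e_i\otimes e_i=\sum e_i\otimes D_{\mu^2}e_i,$$
a conjugation reduces us to $\omega=1$. Then $s$ is basic. In the easy quantum group $G'$ of Section 5 we have $uu^T=s\cdot1$, hence $u=s\bar u=\bar us$. So $s$ is central. Corollary 4.3 applies with $\mathcal S=\{s^k,s^ku:k\in\mathbb Z\}$, and $G$ is easy.

**Type O, with $u=t\oplus x$.** Choose a real orthonormal basis of $V_N$, and put $u^x=x$ and $u^y=tx$. Let $\mathcal C$ be the category of noncrossing pairings on $x,\bar x,y,\bar y$ that give $G$-intertwiners in dimension $N-1$. Then $G\subset G'=G_{N-1}(\mathcal C)$. The pair $b$ coloured $y\bar x$ spans $t$, so $bb^*\in\mathcal C$.

Now call a character basic if it is spanned by the vector of a noncrossing pairing. As in Section 5, it is a character of $G'$, and it is trivial on $G$ only if it is trivial on $G'$. Let $\mathcal S$ consist of the basic characters and the representations $gu^ch$, where $g,h$ are basic characters and $c$ is a colour.

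All these letters have type O, so a product of two contains no letter. A character in such a product must be the unique $S_N^+$-invariant line in $V_N\otimes V_N$, so it is basic. By Corollary 4.3, $G=G'$, which is in family (4). This proves Theorem C. ∎

### Proof of Corollary D

Suppose $u=\bar u$ is irreducible. In type O, Corollary 4.3 with $\mathcal S=\{1,u\}$ gives $G=O_N^+$.

In the other types, if $D_\omega$ normalises $u$, then $D_{\bar\omega}$ normalises $\bar u=u$. Uniqueness gives $\omega=\pm1$, and we may assume that $u$ is normalised.

In type H, $G$ is easy. Among the seven one-colour categories, only that of $H_N^+$ makes $u$ thick and irreducible.

In type S, $u=As=s^{-1}A$. Restricting the equality $u\bar u=\bar uu$ to the copy of $V_{N+1}$ gives $A=s^{-1}As$. So $s$ is central and $s^2=1$. By the type S case above, $G$ is $S_{N+1}^+$ or $S_{N+1}^+\times\mathbb Z_2$.

Finally, suppose $K\subset G\subset O_N^+$, where $K$ is $H_N^+$ or $S_{N+1}^+\times\mathbb Z_2$. Then $\lambda_G(u)$ is a $K$-subrepresentation of the irreducible representation $\lambda_K(u)$. If it is zero, then $G=O_N^+$. Otherwise $u$ has the same type and normalisation for $G$ as for $K$, so $G=K$. ∎
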